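\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ind}{\operatorname{index}}

\title{The Gaussian volume spectrum and self-shrinkers of large entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The first min-max value of Gaussian area above the planes is the entropy of the round sphere. We study the whole sequence $\omega_1\le\omega_2\le\cdots$ of min-max values in $\R^{n+1}$. For $2\le n\le 6$ we prove that each $\omega_p$ is the entropy of a connected, smooth, properly embedded self-shrinker, with multiplicity one and Morse index at most $p$. For every $n\ge2$ we prove a Weyl law for $\omega_p$. As a consequence, for $2\le n\le 6$ every interval $[\Lambda,\Lambda+1]$ with $\Lambda\ge1$ contains the entropy of an embedded self-shrinker of index $O(\Lambda^{n+1})$. In $\R^3$ its genus is $O(\Lambda^3)$. The main tool is a comparison between Gaussian space and smooth metrics on the sphere, with a relative error independent of $p$.
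\end{abstract}

\section{Introduction}

Ketover and Zhou \cite{KZ} bounded the entropy of embedded two-spheres in $\R^3$ from below by studying one min-max value of Gaussian area, the first one above the planes. Their work leads to the following question:

\medskip
\noindent\emph{What are the higher min-max values of Gaussian area, and are they entropies of embedded self-shrinkers?}
\medskip

We first recall the objects involved. Throughout, $n\ge2$ and
\[
w(x)=(4\pi)^{-n/2}e^{-|x|^2/4},\qquad x\in\R^{n+1}.
\]
The \emph{Gaussian area} of a hypersurface is $F(\Sigma)=\int_\Sigma w\,d\mathcal H^n$. This is its area in the metric $g=w^{2/n}dx^2$. The critical points of $F$ are the \emph{self-shrinkers}, which model singularities of mean curvature flow. The \emph{entropy} $\lambda(\Sigma)$ is the supremum of $F$ over all translates and dilates of $\Sigma$. A properly embedded self-shrinker with $F(\Sigma)<\infty$ has polynomial volume growth and satisfies $\lambda(\Sigma)=F(\Sigma)$; see \cite[\S7.2]{CM12} and the appendix of \cite{KZ}. Its \emph{Morse index} is the supremum of the dimensions of spaces of compactly supported functions on which
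\begin{equation}\label{Q}
Q(\phi)=\int_\Sigma\Big(|\nabla\phi|^2-\big(|A|^2+\tfrac12\big)\phi^2\Big)w
\end{equation}
is negative definite.

The bottom of the entropy scale has been studied closely. Colding--Ilmanen--Minicozzi--White \cite{CIMW} showed that the round sphere has the least entropy among closed self-shrinking hypersurfaces. Bernstein--Wang \cite{BW} and Zhu \cite{Zhu} extended this to all closed hypersurfaces. The min-max proof in \cite{KZ} covers two-spheres, and its extension to higher genus was left conditional on an index bound for Gaussian min-max.

Higher up, our knowledge comes from particular constructions. These include the gluing constructions of \cite{KKM,Ng}, the equivariant min-max constructions of \cite{K,BNS}, and the stackings of planes of Shao--Zou \cite{SZ}, which have arbitrarily many ends.

On a closed manifold there is a general theory. The \emph{volume spectrum}, which goes back to Gromov and Guth \cite{Gr,Gu}, obeys the Weyl law of Liokumovich--Marques--Neves \cite{LMN}. For generic metrics, Zhou \cite{Z} showed that it is realized with multiplicity one. The Gaussian metric is incomplete, has unbounded curvature and is not generic, so neither theorem applies to it directly.

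Let $\omega_p$ be the $p$-th Gaussian width, defined in \S\ref{setup}. Our main results are the following.

\begin{theorem}\label{realize}
Let $2\le n\le6$. For every $p\ge1$ there is a connected, smooth, properly embedded self-shrinker $\Sigma_p\subset\R^{n+1}$ with
\[
\lambda(\Sigma_p)=\omega_p\qquad\text{and}\qquad\ind(\Sigma_p)\le p .
\]
\end{theorem}

No multiplicity appears in this statement, and no genericity is assumed.

\begin{theorem}\label{weyl}
For every $n\ge2$,
\[
\lim_{p\to\infty}\omega_p\,p^{-\frac1{n+1}}=a(n)\Big(\frac n{n+1}\Big)^{n/2},
\]
where $a(n)>0$ is the constant in the Weyl law of \cite{LMN}.
\end{theorem}

\begin{corollary}\label{cor}
Let $2\le n\le6$. There is a constant $C=C(n)$ with the following property. For every $\Lambda\ge1$ there is a connected, smooth, properly embedded self-shrinker $\Sigma\subset\R^{n+1}$ with
\[
\Lambda\le\lambda(\Sigma)\le\Lambda+1,\qquad \ind(\Sigma)\le C\Lambda^{n+1}.
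\]
If $n=2$, then also $\operatorname{genus}(\Sigma)\le C\Lambda^3$.
\end{corollary}

In particular, an estimate $\lambda\le C(1+\operatorname{genus})^\alpha$ for all embedded self-shrinkers in $\R^3$ can hold only if $\alpha\ge1/3$.

\begin{remark}
The deep inputs are the theorems of \cite{LMN} and \cite{Z}, which we use as they stand. What is new here is their passage to Gaussian space. In our view the main open problem growing out of \cite{KZ} is the conjecture of Colding--Minicozzi \cite{CM20} that the round sphere minimizes entropy in every codimension; see \cite{Wa} for self-shrinking two-spheres. This paper does not settle that conjecture.
\end{remark}

Here is an outline of the argument. We add a tiny multiple of the spherical area weight to $w$. This gives a smooth metric on $\Sp^{n+1}=\R^{n+1}\cup\{\infty\}$. A radial map stretches a large ball over the whole punctured sphere while increasing Gaussian area by an arbitrarily small factor. It follows that the widths of the new metric agree with the Gaussian widths up to a factor close to $1$, uniformly in $p$. This proves Theorem \ref{weyl}.

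For Theorem \ref{realize} we apply Zhou's theorem to generic metrics near these, and pass to the limit. Two things could go wrong: area could escape to infinity, or several sheets could collapse onto one. A radial first variation excludes the first. The second would produce a stable self-shrinker, and there are none.

Section \ref{setup} sets up the widths. Part I (\S\ref{comparison} and \S\ref{consequences}) contains the comparison, the Weyl law and its consequences. Part II (\S\ref{prelim}, \S\ref{tight} and \S\ref{mult}) proves Theorem \ref{realize}.

\section{Min-max values of Gaussian area}\label{setup}

Let $\mathcal C$ be the space of sets $\Omega\subset\R^{n+1}$ of locally finite perimeter with $F(\partial\Omega)<\infty$. Here $\partial\Omega$ denotes the reduced boundary, and $\mathcal C$ carries the $L^1_{\rm loc}$ topology. Let $\gamma$ be the probability measure proportional to $w\,dx$.

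\begin{definition}\label{sweep}
Let $\tilde X\to X$ be a double cover of a finite complex, with deck transformation $\tau$ and characteristic class $\alpha\in H^1(X;\mathbb Z_2)$. A \emph{$p$-sweepout} is a continuous map $\Omega:\tilde X\to\mathcal C$ such that
\begin{itemize}
\item $\Omega(\tau\xi)$ is the complement of $\Omega(\xi)$;
\item $\alpha^p\ne0$;
\item mass does not concentrate: for each compact $K\subset\R^{n+1}$,
\[
\lim_{r\to0}\ \sup_{\xi\in\tilde X,\ y\in K}F\big(\partial\Omega(\xi)\cap B_r(y)\big)=0.
\]
\end{itemize}
The \emph{$p$-th Gaussian width} $\omega_p$ is the infimum of $\sup_\xi F(\partial\Omega(\xi))$ over all $p$-sweepouts.
\end{definition}

On $\Sp^{n+1}$ every mod $2$ $n$-cycle bounds exactly two sets, which are complementary. So the same definition on $\Sp^{n+1}$, with a smooth metric $h$, gives the usual volume spectrum $\omega_p(h)$ of \cite{LMN,Z}.

By the Borsuk--Ulam theorem, $\alpha^p\neq0$ forces every continuous odd map $\tilde X\to\R^p$ to have a zero.

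\medskip
\noindent\textbf{Example 1.} The half-spaces $\{v\cdot x+c>0\}$, with $(v,c)\in\Sp^{n+1}$, form an $(n+1)$-sweepout with $F\le1$. Conversely, every $1$-sweepout contains a set with $\gamma(\Omega)=1/2$. Such a set has $F(\partial\Omega)\ge1$ by the Gaussian isoperimetric inequality \cite{B,ST}. Hence
\[
\omega_1=\dots=\omega_{n+1}=1.
\]

\noindent\textbf{Example 2.} The sets $\{b|x|^2+v\cdot x+c>0\}$, with $(b,v,c)\in\Sp^{n+2}$, form an $(n+2)$-sweepout by spheres and hyperplanes. So $\omega_{n+2}\le\lambda(\Sp^n)$. For $n\le6$, Theorem \ref{realize} shows that equality holds, which recovers the value studied in \cite{KZ}.

To see this, note that every $(n+2)$-sweepout contains a set with $\gamma(\Omega)=1/2$ and $\int_\Omega x\,d\gamma=0$. No half-space satisfies both conditions. Compactness and the equality case of the isoperimetric inequality \cite{CK} therefore give $\omega_{n+2}>1$. Thus $\Sigma_{n+2}$ is not a plane and has index at most $n+2$. By \cite{CM12,I} it is a round sphere or cylinder. Each of these has entropy at least $\lambda(\Sp^n)$ \cite{St}.

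\part{The Weyl law}

\section{Comparison with metrics on the sphere}\label{comparison}

Put $w_S=(1+|x|^2)^{-n}$, so that $w_S^{2/n}dx^2$ is a round metric on $\Sp^{n+1}=\R^{n+1}\cup\{\infty\}$. For $R\ge1$ define
\begin{equation}\label{hR}
u_R=w+e^{-R^2/2}w_S,\qquad h_R=u_R^{2/n}dx^2 .
\end{equation}
The quotient $w/w_S$ extends smoothly by zero at $\infty$. Hence $h_R$ is a smooth Riemannian metric on $\Sp^{n+1}$. The $h_R$-area of a hypersurface is $\int u_R\,d\mathcal H^n$.

\begin{proposition}\label{compare}
There are numbers $\delta_R\to0$, depending only on $n$ and $R$, such that for all $p\geq 1$,
\[
\omega_p\le\omega_p(h_R)\le(1+\delta_R)\,\omega_p .
\]
\end{proposition}

\begin{proof}
A $p$-sweepout of $\Sp^{n+1}$ restricts to a $p$-sweepout of $\R^{n+1}$, and $w\le u_R$. This gives the first inequality.

For the second, consider the diffeomorphism
\[
\Psi:B_R\to\R^{n+1},\qquad \Psi(x)=tx,\qquad t=t(x)=\Big(1-\frac{|x|^2}{R^2}\Big)^{-1}\ge1 .
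\]
Its differential has the eigenvalue $t$ in the $n$ angular directions and the eigenvalue $2t^2-t$ in the radial direction. We have $t\le2t^2-t\le t^3$. Since $|x|^2=R^2(t-1)/t$,
\[
|\Psi|^2=R^2t(t-1),\qquad
|\Psi|^2-|x|^2=R^2(t-1)^2\,\frac{t+1}{t}\ge R^2(t-1)^2 .
\]
Let $J$ be the Euclidean Jacobian of $\Psi$ on any $n$-plane. Then
\[
J\le(2t^2-t)\,t^{n-1}\le t^{3n}.
\]
For the Gaussian weight this gives
\begin{equation}\label{JG}
\frac{w(\Psi)J}{w}\le\exp\Big(3n(t-1)-\frac{R^2(t-1)^2}{4}\Big)\le e^{9n^2/R^2}.
\end{equation}
For the spherical weight, use $1+R^2t(t-1)\ge t^2-t+1\ge t^2/2$ to get
\begin{equation}\label{JS}
w_S(\Psi)J\le\frac{2t^{n+1}}{(t^2/2)^n}=2^{n+1}t^{1-n}.
\end{equation}
On $B_R$ we have $w\ge(4\pi)^{-n/2}e^{-R^2/4}$. Combining \eqref{JG} and \eqref{JS},
\begin{equation}\label{Jtotal}
u_R(\Psi)J\le(1+\delta_R)\,w,\qquad
1+\delta_R:=e^{9n^2/R^2}+2^{n+1}(4\pi)^{n/2}e^{-R^2/4}.
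\end{equation}

Now let $\Omega:\tilde X\to\mathcal C$ be a $p$-sweepout with $\sup F(\partial\Omega(\xi))<\infty$, and put
\[
\Omega'(\xi)=\Psi\big(\Omega(\xi)\cap B_R\big)\subset\Sp^{n+1}.
\]
The point $\infty$ carries no perimeter. So by the area formula and \eqref{Jtotal}, $\Omega'(\xi)$ has finite perimeter, and its boundary has $h_R$-area at most $(1+\delta_R)F(\partial\Omega(\xi))$.

The map $\Omega'$ takes $\tau$ to complementation. It is continuous in $L^1(\Sp^{n+1})$, because the differential of $\Psi$ into the round sphere is bounded: its norm is at most $2t^2/(1+|\Psi|^2)\le4$.

It remains to check that mass does not concentrate. On compact subsets of $\R^{n+1}$ this is inherited from $\Omega$. A small ball about $\infty$ pulls back to a region $\{t>T\}$ with $T$ large. By \eqref{JG} and \eqref{JS}, and since $n\geq 2$, the ratio $u_R(\Psi)J/w$ tends to zero uniformly on this region as $T\to\infty$. So the mass in such a ball is small, uniformly in $\xi$.

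Thus $\Omega'$ is a $p$-sweepout of $\Sp^{n+1}$, and the second inequality follows.
\end{proof}

\section{Proof of the Weyl law and of Corollary \ref{cor}}\label{consequences}

\begin{proof}[Proof of Theorem \ref{weyl}]
The Weyl law of \cite{LMN} states that for a smooth metric $h$ on a closed $(n+1)$-manifold,
\[
\lim_{p\to\infty}\omega_p(h)\,p^{-\frac1{n+1}}=a(n)\operatorname{vol}(h)^{\frac n{n+1}}.
\]
By Proposition \ref{compare}, the upper and lower limits of $\omega_p\,p^{-1/(n+1)}$ both lie between
\[
(1+\delta_R)^{-1}a(n)\operatorname{vol}(h_R)^{\frac n{n+1}}
\quad\text{and}\quad
a(n)\operatorname{vol}(h_R)^{\frac n{n+1}} .
\]
As $R\to\infty$, dominated convergence gives
\[
\operatorname{vol}(h_R)=\int u_R^{\frac{n+1}n}dx\ \longrightarrow\ \int w^{\frac{n+1}n}dx=\Big(\frac n{n+1}\Big)^{\frac{n+1}2}.
\]
The theorem follows.
\end{proof}

Next we bound the gaps between consecutive widths, by a suspension construction.

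\begin{lemma}\label{gap}
For every $p\ge1$ we have $\omega_{p+1}\le\omega_p+1$.
\end{lemma}

\begin{proof}
Let $\Omega:\tilde X\to\mathcal C$ be a $p$-sweepout. For $s\in[0,1]$ let $U_s=\{x_1>\cot(\pi s)\}$, with $U_0=\emptyset$ and $U_1=\R^{n+1}$. Define
\[
\hat\Omega(\xi,s)=\Omega(\xi)\cup U_s,\qquad
\hat\Omega(\xi,-s)=\Omega(\xi)\setminus U_s .
\]
This is a continuous family on the suspension of $\tilde X$. It takes the free involution $(\xi,s)\mapsto(\tau\xi,-s)$ to complementation.

The boundary of $\hat\Omega(\xi,\pm s)$ lies in $\partial\Omega(\xi)\cup\partial U_s$. So mass does not concentrate, and the Gaussian area is at most $F(\partial\Omega(\xi))+1$.

The quotient of the suspension by the involution is the Thom space of the line bundle over $X$ associated with $\tilde X$. The characteristic class of the new double cover is the Thom class $u$. By the Thom isomorphism, $u^{p+1}=\alpha^pu\ne0$. Thus $\hat\Omega$ is a $(p+1)$-sweepout.
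\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{weyl} and Example 1, there is $c=c(n)>0$ with $\omega_p\ge c\,p^{1/(n+1)}$ for all $p$. Let $p$ be the least integer with $\omega_p\ge\Lambda$. Since $\omega_1=1$, Lemma \ref{gap} gives $\omega_p\le\Lambda+1$. Hence $p\le C\Lambda^{n+1}$, and the self-shrinker $\Sigma_p$ of Theorem \ref{realize} has the required entropy and index.

For $n=2$, Impera--Rimoldi--Savo \cite{IRS} proved that the index of a properly embedded self-shrinker is at least two thirds of its genus. This gives the genus bound.
\end{proof}

\part{Realization by self-shrinkers}

In this part $2\le n\le6$, and $p$ is fixed.

\section{Preliminaries}\label{prelim}

A metric is \emph{bumpy} if no closed immersed minimal hypersurface carries a nontrivial Jacobi field. Bumpy metrics are dense in the $C^\infty$ topology \cite{W}. We use the following two theorems.

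\begin{theorem}[Zhou {\cite[Theorem A]{Z}}]\label{zhou}
Let $h$ be a bumpy metric on a closed manifold of dimension $n+1$, with $3\le n+1\le7$. There is a closed, smooth, embedded, two-sided minimal hypersurface, possibly disconnected, whose area counted with multiplicity one is $\omega_p(h)$ and whose index is at most $p$.
\end{theorem}

\begin{theorem}[Schoen--Simon \cite{SS}, Sharp \cite{Sh}]\label{sharp}
Let $g_i\to g$ smoothly on compact subsets of $\R^{n+1}$, with $2\le n\le6$. Let $\Sigma_i$ be properly embedded $g_i$-minimal hypersurfaces with index at most $p$ and locally uniformly bounded area. Then a subsequence converges as varifolds to a smooth, properly embedded $g$-minimal hypersurface, with an integer multiplicity on each component. Away from a finite set the convergence is locally smooth and graphical, with that multiplicity.
\end{theorem}

Sharp states his theorem on closed manifolds and allows the metric to vary in his appendix. The proof is local, and Theorem \ref{sharp} is its local form.

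We also use the Frankel property: any two properly embedded self-shrinkers with polynomial volume growth intersect. See \cite[Appendix C]{CCMS}.

Finally we record that self-shrinkers are unstable \cite{CM12}, even after finitely many points are removed.

\begin{lemma}\label{unstable}
Let $\Sigma$ be a nonempty properly embedded self-shrinker with $F(\Sigma)<\infty$, and let $Y\subset\Sigma$ be finite. Then $\Sigma\setminus Y$ and $\Sigma$ have the same index, and this index is positive.
\end{lemma}

\begin{proof}
Since $n\ge2$, points have zero capacity. So every function in $C_c^\infty(\Sigma)$ is a $W^{1,2}$ limit of functions in $C_c^\infty(\Sigma\setminus Y)$ supported in a fixed compact subset of $\Sigma$. This proves the first claim.

For the second, let $\eta_\rho$ be a cutoff function equal to $1$ on $B_\rho$ and to $0$ outside $B_{2\rho}$, with gradient at most $2/\rho$. By \eqref{Q},
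\[
Q(\eta_\rho)\le4\rho^{-2}F(\Sigma)-\tfrac12F(\Sigma\cap B_\rho),
\]
which is negative for large $\rho$.
\end{proof}

\section{No area escapes to infinity}\label{tight}

Ketover and Zhou \cite{KZ} remove mass at infinity by flowing along a radial vector field. Here the approximating hypersurfaces are already minimal, so the first variation along a radial field is enough.

Write $r=|x|$ and set $\rho_j=2^j\sqrt{2n+2}$ for $j\ge0$. Choose smooth functions $\phi_j(r)$ with
\[
\phi_j=0\ \text{ for } r\le\rho_j,\qquad
\phi_j=1\ \text{ for } r\ge\rho_{j+1},\qquad
0\le r\phi_j'\le4 .
\]
The vector field $X_j=\phi_j(r)\,x$ extends smoothly to $\Sp^{n+1}$.

For each integer $i\geq 1$, let $h_i$ and $u_i$ be given by \eqref{hR} with $R=i$. Choose a bumpy metric $g_i$ on $\Sp^{n+1}$ so close to $h_i$ that the following hold:
\begin{enumerate}
\item[(i)] on every $n$-plane, the ratio $\kappa_i$ of the area elements of $h_i$ and $g_i$ satisfies $|\kappa_i-1|\le\frac1{2i}$;
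\item[(ii)] for every $j\le i$ and every $n$-plane $S$,
\[
\big|\kappa_i\operatorname{div}^{h_i}_SX_j-\operatorname{div}_S^{g_i}X_j\big|\le\tfrac1i ;
\]
\item[(iii)] $\|g_i-h_i\|_{C^i(B_i)}\le1/i$.
\end{enumerate}
Then $g_i\to g$ smoothly on compact subsets of $\R^{n+1}$. By (i) and Proposition \ref{compare}, $\omega_p(g_i)\to\omega_p$.

Let $\Gamma_i$ be the $g_i$-minimal hypersurface given by Theorem \ref{zhou}. Let $\mu_i$ be its area measure with respect to $h_i$. Then
\begin{equation}\label{mass}
\mu_i(\Sp^{n+1})\to\omega_p .
\end{equation}

\begin{proposition}\label{tail}
For every $j\ge0$,
\[
\limsup_{i\to\infty}\ \mu_i\big(\{r\ge\rho_j\}\big)\le\big(\tfrac45\big)^j\omega_p .
\]
\end{proposition}

\begin{proof}
Since $\Gamma_i$ is $g_i$-minimal, (ii) shows that for fixed $j$ its first variation along $X_j$, measured in $h_i$, tends to zero. In Euclidean terms,
\begin{equation}\label{firstvar}
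\int_{\Gamma_i}\Big(\phi_j\,(nu_i+r\,\partial_ru_i)+u_i\,\phi_j'\,\frac{|x^\top|^2}{r}\Big)\,d\mathcal H^n=o(1).
\end{equation}
For $r^2\ge2n+2$ we have
\[
nw+r\,\partial_rw=\Big(n-\frac{r^2}2\Big)w\le-w,\qquad
nw_S+r\,\partial_rw_S=n\,\frac{1-r^2}{1+r^2}\,w_S\le-w_S .
\]
Hence $nu_i+r\,\partial_ru_i\le-u_i$ on the support of $\phi_j$.

Put $m_{i,j}=\mu_i(\{r\ge\rho_j\})$. Using $|x^\top|\le r$ in \eqref{firstvar}, we obtain
\[
m_{i,j+1}\le\int\phi_j\,d\mu_i\le\int r\phi_j'\,d\mu_i+o(1)\le4\,(m_{i,j}-m_{i,j+1})+o(1).
\]
Thus $m_{i,j+1}\le\frac45\,m_{i,j}+o(1)$. The claim follows from \eqref{mass} by induction on $j$.
\end{proof}

\section{Multiplicity one and the proof of Theorem \ref{realize}}\label{mult}

Apply Theorem \ref{sharp} to $\Gamma_i\cap\R^{n+1}$ and pass to a subsequence. The limit is supported on a smooth, properly embedded self-shrinker $\Sigma$, and the convergence is graphical away from a finite set $Y$.

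By \eqref{mass} and Proposition \ref{tail}, the limit varifold has Gaussian area exactly $\omega_p$. In particular $\Sigma$ is nonempty and $F(\Sigma)<\infty$. By the Frankel property $\Sigma$ is connected. So the multiplicity is a single integer $m\ge1$, and
\begin{equation}\label{mF}
m\,F(\Sigma)=\omega_p .
\end{equation}

\begin{lemma}\label{one}
The multiplicity is $m=1$.
\end{lemma}

\begin{proof}
We use the standard argument that collapsing sheets produce a positive Jacobi field, as in \cite{Sh}. Suppose that $m\ge2$.

A properly embedded hypersurface of $\R^{n+1}$ is two-sided, and $\Sigma\setminus Y$ is connected. Fix $q\in\Sigma\setminus Y$, and let $U\Subset\Sigma\setminus Y$ be a connected domain containing $q$. For large $i$, the part of $\Gamma_i$ lying near $U$ consists of $m$ normal graphs over $U$, which converge smoothly to $U$. Since $\Gamma_i$ is embedded and has multiplicity one, these graphs are strictly ordered.

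Let $v_i>0$ be the difference between the top and bottom graphs. Both graphs are minimal for the same metric $g_i$. Therefore $v_i$ solves a homogeneous linear elliptic equation, whose coefficients converge to those of the Jacobi equation of $\Sigma$ in the metric $g$.

By the Harnack inequality and Schauder estimates, a subsequence of $v_i/v_i(q)$ converges to a positive Jacobi field on $U$. Exhausting $\Sigma\setminus Y$ by such domains, we obtain a positive Jacobi field on all of $\Sigma\setminus Y$. Hence $\Sigma\setminus Y$ is stable, which contradicts Lemma \ref{unstable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
By \eqref{mF} and Lemma \ref{one}, $\lambda(\Sigma)=F(\Sigma)=\omega_p$.

Suppose that $\ind(\Sigma)\ge p+1$. By Lemma \ref{unstable}, the second variation is negative definite on a $(p+1)$-dimensional space of variations supported in a compact subset of $\Sigma\setminus Y$. Near that subset, $\Gamma_i$ converges smoothly to $\Sigma$ as a single graph, and $g_i\to g$ smoothly. So for large $i$ these variations transfer to a $(p+1)$-dimensional negative space on $\Gamma_i$. This contradicts $\ind(\Gamma_i)\le p$.

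Thus $\Sigma_p=\Sigma$ has all the stated properties.
\end{proof}

\end{document}
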